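\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Ga}{\Gamma}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\A}{\mathrm A}
\newcommand{\Sy}{\mathrm S}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\AGL}{\mathrm{AGL}}
\newcommand{\GaL}{\Gamma\mathrm L}
\newcommand{\QZ}{\mathrm{QZ}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[$4$-arc-transitive graphs]{On $4$-arc-transitive graphs with infinite vertex-stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Weiss proved that no finite graph of valency at least three is $8$-arc-transitive. We extend this to all connected locally finite graphs other than trees. In fact, we prove that a $4$-arc-transitive group with infinite vertex-stabilizers is $s$-arc-transitive for every $s$. We also extend Lu's theorem on edge-primitive $2$-arc-transitive graphs to infinite stabilizers, and give an edge-primitive example showing that $4$ cannot be replaced by $3$.
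\end{abstract}

\maketitle

\section{Introduction}

Throughout, graphs are simple, connected and locally finite. Both graphs and groups may be infinite.

Let $\Ga$ be a regular graph of valency $d\ge3$ and let $G\le\Aut\Ga$. An \emph{$s$-arc} is a walk $(v_0,\dots,v_s)$ with $v_{i-1}\ne v_{i+1}$ for $0<i<s$. We call $G$ \emph{$s$-arc-transitive} if it is transitive on the $s$-arcs, and \emph{edge-primitive} if it is primitive on the edges. The same terms are applied to $\Ga$ when $G=\Aut\Ga$. We write $\Ga(v)$ for the set of neighbors of $v$, and $G_v^{[n]}$ for the pointwise stabilizer of the ball of radius $n$ about $v$.

Tutte \cite{Tutte} showed that $s\le5$ for finite $s$-arc-transitive cubic graphs. Work of Gardiner \cite{Gardiner} and others led to the theorem of Weiss \cite{Weiss} that $s\le7$ for finite graphs of any valency $d\ge3$. Moreover, if $s\ge4$ then $G_v$ induces on $\Ga(v)$ a group with normal subgroup $\PSL(2,d-1)$. Much of the theory of symmetric graphs depends on these results. For instance, they underlie the classification of finite edge-primitive $4$-arc-transitive graphs by Li and Zhang \cite{LZ}. The same local theory enters the proof of Lu's theorem \cite{Lu} that a finite edge-primitive $2$-arc-transitive graph of valency $d\ge3$ is complete bipartite or has an almost simple automorphism group.

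Weiss's theorem carries over to infinite graphs when the vertex-stabilizers are finite. The regular tree shows that it fails for infinite stabilizers, and the question is whether it fails for any other graph. Several cases are known. Thomassen and Woess \cite{TW} proved that a $2$-arc-transitive graph with more than one end is a tree, and Seifter \cite{Seifter} obtained $s\le7$ for graphs of polynomial growth. An arc-transitive cubic graph with infinite stabilizers is a tree, by Tutte's method; see \'Arnad\'ottir, Lederle and M\"oller \cite{ALM}. Burger and Mozes \cite[Proposition 3.3.1]{BM} treated $2$-transitive local actions whose point-stabilizer is nonabelian simple, and Trofimov \cite{Trofimov} studied infinite stabilizers for various prescribed local actions. To our knowledge, no bound on $s$ was known for one-ended graphs in general. In Section \ref{sec:proof} we settle the question for every valency.

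\begin{theorem}\label{main}
Let $\Ga$ be a graph of valency $d\ge3$, and let $G\le\Aut\Ga$ be $4$-arc-transitive. If the vertex-stabilizers of $G$ are infinite, then $G$ is $s$-arc-transitive for every $s$, and $\Ga$ is a tree.
\end{theorem}

\begin{corollary}\label{cor}
Let $\Ga$ be a graph of valency $d\ge3$ which is not a tree, and let $G\le\Aut\Ga$ be $s$-arc-transitive. Then $s\le7$. If $s\ge4$, then $G_v$ is finite, $d-1$ is a prime power and $\PSL(2,d-1)\unlhd G_v^{\Ga(v)}$.
\end{corollary}

In Section \ref{sec:edge} we prove the counterpart of Lu's theorem for infinite stabilizers. Here $\Aut\Ga$ carries the topology of pointwise convergence.

\begin{theorem}\label{edge}
Let $\Ga$ be an edge-primitive $2$-arc-transitive graph of valency $d\ge3$ such that $\Aut\Ga$ has infinite vertex-stabilizers. Then $\Aut\Ga$ has a closed, topologically simple normal subgroup with trivial centralizer. If $\Ga$ is not a tree, then it is not $4$-arc-transitive.
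\end{theorem}

\noindent\textbf{Remarks on Theorem \ref{main}.}

(1) The number $4$ is best possible. Example \ref{ex} is an edge-primitive $3$-arc-transitive graph which has infinite stabilizers and is not a tree.

(2) The theorem also gives information when $\Ga$ is a tree. A closed subgroup of $\Aut\Ga$ which is $s$-arc-transitive for all $s$ is $2$-transitive on the ends \cite[Lemma 3.1.1]{BM}. This conclusion therefore holds for every closed subgroup which is non-discrete and $4$-arc-transitive and, by Weiss's theorem, for every closed $8$-arc-transitive subgroup.

(3) The arguments for finite graphs use centers of finite $p$-subgroups of $G_v$, which are not available here. Instead we follow a normal subgroup of $G_v$ along an arc until it first becomes intransitive on the extensions of the arc. A commutator argument then produces a relation near the other end of the arc, and this relation can be transferred to a ball of radius two. We use the classification of finite simple groups through the list of $2$-transitive groups and Lemma \ref{factor}. Factorizations have been applied to $s$-arcs before, for example in \cite{GLX,LSS}. We do not treat vertex-intransitive locally $s$-arc-transitive graphs.

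\section{Preliminaries}

If a group $X$ acts on a set $\Omega$, then $X^\Omega$ denotes the induced permutation group.

\subsection{Doubly transitive groups}

We need the following part of \cite[Proposition 3.3]{GLX}.

\begin{lemma}\label{factor}
Let $A$ be a finite almost simple group with socle $S$. Suppose that $A=A_1A_2$, where $A_1\cong A_2$ and $S\not\le A_1$. Then $A_1$ is almost simple, and $S$ is $\A_6$, $\mathrm M_{12}$, $\mathrm{Sp}(4,2^f)$ or $\mathrm P\Omega^+(8,r)$.
\end{lemma}

In this subsection, $L$ is a $2$-transitive group of finite degree $d=q+1\ge3$. Let $B$ be a point-stabilizer, viewed as a transitive group on the set $\Delta$ of the other $q$ points, and let $H$ be a point-stabilizer in $B$.

If $M$ is maximal among the intransitive normal subgroups of $B$, then we call the set $\Sigma$ of $M$-orbits a \emph{top} of $B$. Every intransitive normal subgroup of $B$ acts trivially on some top. Every normal subgroup properly containing $M$ is transitive on $\Delta$. Hence $B^\Sigma=B/M$, and every proper quotient of $B^\Sigma$ is a quotient of $H$. If $B$ is soluble, then $B^\Sigma$ is primitive, and its socle is a self-centralizing minimal normal subgroup of order $|\Sigma|$.

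\begin{lemma}\label{cases}
At least one of the following holds.
\begin{enumerate}
\item[(1)] Either $q$ is a prime, or $L$ has socle $\PSL(2,q)$ in its natural action, or $d=7$ and $L\ge\A_7$.
\item[(2)] The group $B$ is soluble, and
\begin{enumerate}
\item[(a)] no chief factor of $H$ has order equal to the size of a top;
\item[(b)] every transitive normal subgroup of $B$ has a nontrivial verbal subgroup which acts trivially on every top.
\end{enumerate}
\item[(3)] The group $B$ has exactly one nonabelian composition factor $S$. Let $D$ be the last term of the derived series of $B$, and $\Sigma$ the set of orbits of the soluble radical of $B$. Then $B^\Sigma$ is almost simple with socle $S$, and
\begin{enumerate}
\item[(a)] no transitive group $A$ with $S\le A\le B^\Sigma$ is the product of a point-stabilizer and a subgroup isomorphic to it;
\item[(b)] either $D$ is transitive on $\Delta$, or $L$ is affine, $q\ge6$, and $B$ induces a group of prime order on the set of $D$-orbits.
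\end{enumerate}
\item[(4)] The group $L$ is affine, $B\le\GaL(1,d)$ and $q\ge6$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the list of $2$-transitive groups; see \cite[Tables 7.3 and 7.4]{Cameron}, \cite[Appendix 1]{Liebeck} and \cite{Huppert}. Assume that neither (1) nor (4) holds.

If $B$ is soluble, then $L$ appears in the table below. The first two rows give the socle of $L$, and the last seven rows are affine.
\[
\begin{array}{l|l|l|l}
L&B&H&\text{sizes of tops}\\ \hline
\mathrm{PSU}(3,r),\ r\ge3&U{:}H&\text{metacyclic}&r^2\\
\mathrm{Sz}(r),\ \mathrm{Ree}(r),\ r\ge8&U{:}H&\text{metacyclic}&r\\
\mathrm P\GaL(2,8),\ d=28&\ZZ_9{:}\ZZ_6&\ZZ_2&3,\ 3\\
\PSL(3,2)&\Sy_4&\ZZ_2^2&3\\
\PSL(3,3)&\AGL(2,3)&\text{supersoluble}&4\\
d=5&\ZZ_4&1&2\\
d=3^2&\SL(2,3),\ \GL(2,3)&\le\Sy_3&4\\
d=5^2&\SL(2,3)\unlhd B,\ |B|\text{ divides }96&2\text{-group}&3\\
d=7^2&2.\Sy_4,\ \ZZ_3\times2.\Sy_4&\le\ZZ_3&2\\
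d=11^2&\ZZ_5\times\SL(2,3),\ \ZZ_5\times\GL(2,3)&\le\ZZ_2&3,\ 5\\
d=23^2&\ZZ_{11}\times2.\Sy_4&1&2,\ 11\\
d=3^4&2^{1+4}{:}\ZZ_5\unlhd B,\ |B|\text{ divides }640&2\text{-group}&5
\end{array}
\]
In the first two rows, $U$ is a nonabelian regular normal subgroup of prime power order, and $H$ acts faithfully and irreducibly on $U/\Phi(U)$, whose order is not a prime. So a normal subgroup of $B$ either lies in $\Phi(U)$ or contains $U$, and the $\Phi(U)$-orbits form the only top. In the other rows the tops are read off from the normal subgroups of $B$. This gives (2a).

Let $N$ be a transitive normal subgroup of $B$. In the rows marked $d=28$, $5$, $11^2$ and $23^2$, the subgroup generated by the $k$th powers in $N$ satisfies (2b), for $k=6$, $2$, $30$ and $22$ respectively. In every other row, $B$ has a unique top and no transitive abelian normal subgroup. There the last nontrivial term of the derived series of $N$ satisfies (2b).

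Now let $B$ be insoluble. The list gives three possibilities.
\begin{itemize}
\item $B$ is almost simple with transitive socle. This covers the alternating, symplectic and sporadic socles, together with $\PSL(2,11)$ of degree $11$.
\item $L$ has socle $\PSL(n,r)$ with $n\ge3$. Then $D=r^{n-1}{:}\SL(n-1,r)$ is transitive on $\Delta$, and $\Sigma$ corresponds to the set of lines through the fixed point.
\item $L$ is affine, and $D$ is one of $\SL(n,r)$, $\mathrm{Sp}(2n,r)'$, $\mathrm G_2(r)'$, $\A_7$, $\SL(2,13)$, $2^{1+4}.\A_5$ and $\SL(2,5)$. It is transitive on $\Delta$ unless $D=\SL(2,5)$ and $d=3^4$, $19^2$, $29^2$ or $59^2$. In those cases it has $2$, $3$, $7$ or $29$ orbits respectively, and $B$ permutes them regularly.
\end{itemize}
In each case $B$ has just one nonabelian composition factor $S$, and $D$ acts nontrivially on $\Sigma$. Whenever $S$ is one of the groups named in Lemma \ref{factor}, a point-stabilizer in $S$ is soluble or parabolic, so a point-stabilizer in $A$ is not almost simple. (The action of $\A_6$ on six points belongs to case (1).) Thus (3a) follows from Lemma \ref{factor}.
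\end{proof}

\subsection{Stabilizers of arcs}\label{sec:arcs}

In this subsection, $\Ga$ has valency $d=q+1\ge3$, and $G\le\Aut\Ga$ is $s$-arc-transitive but not $(s+1)$-arc-transitive, where $s\ge2$. Then $L=G_v^{\Ga(v)}$ is $2$-transitive, and we use $B$, $H$ and $\Delta$ as above.

Let $\alpha=(v_0,\dots,v_n)$ be an $n$-arc, where $1\le n\le s$. Write $G_\alpha$ for its pointwise stabilizer and $\alpha^-$ for the reversed arc, and put $\Delta(\alpha)=\Ga(v_n)\setminus\{v_{n-1}\}$. An element of $G$ carrying $(v_{n-1},v_n)$ to a fixed arc identifies $\Delta(\alpha)$ with $\Delta$, and the group induced on it by $G_{v_{n-1}v_n}$ with $B$. Two such identifications differ by an element of $B$. So every $B$-invariant partition $\Sigma$ of $\Delta$ determines a partition $\Sigma(\alpha)$ of $\Delta(\alpha)$.

A \emph{normal system} is a family $R$ of subgroups $R_v\le G_v^{[1]}$ with $(R_v)^g=R_{v^g}$ for all vertices $v$ and all $g\in G$. Two examples are
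\[Q_v=G_v^{[1]}\qquad\text{and}\qquad P_v=G_v^{[2]}.\]
Put
\[B_n=G_\alpha^{\Delta(\alpha)}\qquad\text{and}\qquad R(n)=(R_{v_0}\cap G_\alpha)^{\Delta(\alpha)}.\]
Up to conjugacy in $B$, these groups do not depend on the choice of the $n$-arc $\alpha$. We have $R(n)\unlhd B_n$ and $B_1=B$, and $B_n$ is transitive exactly when $n<s$. In particular, for $n<s$ the orbits of $R(n)$ have equal length.

Adding a vertex at the beginning of $\alpha$ shows that
\begin{equation}\label{chain}
Q(n)\le B_{n+1}\le B_n\quad\text{and}\quad|B_n:B_{n+1}|\text{ divides }q\qquad(n<s).
\end{equation}
Since $B_s$ is intransitive,
\begin{equation}\label{last}
R(s-1)\text{ is intransitive for every normal system }R.
\end{equation}
Transitivity on $(n+2)$-arcs gives that
\begin{equation}\label{product}
G_\alpha\text{ is transitive on }\Delta(\alpha^-)\times\Delta(\alpha)\qquad(n\le s-2).
\end{equation}

\begin{lemma}\label{infinite}
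If $G_v$ is infinite, then $P(n)\ne1$ for $2\le n\le s$.
\end{lemma}

\begin{proof}
Suppose that $P(n)=1$. The group $G_v^{[n]}$ lies in $P_v$ and fixes every $n$-arc starting at $v$, so $G_v^{[n]}=G_v^{[n+1]}$. Then $G_v^{[n]}\le G_w^{[n]}$ for all adjacent $v$ and $w$. By connectedness $G_v^{[n]}=1$, and so $G_v$ is finite.
\end{proof}

From now on we fix a vertex $u$. For $a\in\Ga(u)$, write $\Delta_a=\Delta(u,a)$ and $\Sigma_a=\Sigma(u,a)$. The next two lemmas are our main tools.

\begin{lemma}\label{extend}
Let $R$ be a normal system, and let bars denote images in $G_u/R_u$. Let $\alpha$ be an $n$-arc starting at $u$, where $1\le n<s$, and let $\beta$ be an $(n+1)$-arc beginning with $\alpha$. Then $\overline{G_\alpha}$ acts transitively on the set of orbits of $R(n)$, through a quotient of $B_n/R(n)$, and $\overline{G_\beta}$ is a point-stabilizer. In particular, $|\overline{G_\alpha}:\overline{G_\beta}|$ is the number of orbits of $R(n)$, which divides $q$.
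\end{lemma}

\begin{proof}
The group $G_\alpha$ is transitive on $\Delta(\alpha)$ and permutes the orbits of its normal subgroup $R_u\cap G_\alpha$. The orbit containing the last vertex of $\beta$ has stabilizer $(R_u\cap G_\alpha)G_\beta$.
\end{proof}

\begin{lemma}\label{link}
Let $R$ be a normal system, $\Sigma$ a $B$-invariant partition of $\Delta$, and $\alpha=(u,a,\dots)$ an $n$-arc, where $1\le n<s$. Then $\Ga(u)\setminus\{a\}$ can be divided into classes, each as large as an orbit of $R(n)$, with the following property. If $b$ and $c$ lie in the same class and $x\in Q_u\cap G_\alpha$ is trivial on $\Sigma_b$, then $x$ acts on $\Sigma_c$ as an element of a conjugate of $R(n+1)^\Sigma$.
\end{lemma}

\begin{proof}
Let $w$ be the last vertex of $\alpha$, and put $X=R_w\cap G_\alpha\unlhd G_\alpha$. Take as classes the orbits of $X$ on $\Delta(\alpha^-)=\Ga(u)\setminus\{a\}$. Suppose that $c=b^y$ with $y\in X$. Then $x^y$ lies in $Q_u$ and is trivial on $\Sigma_c$. Hence $x$ acts on $\Sigma_c$ in the same way as
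\[(x^y)^{-1}x=[y,x]\in X\cap Q_u.\]
This commutator lies in $R_w$ and fixes the $(n+1)$-arc $(\alpha^-,c)$, which starts at $w$.
\end{proof}

\section{The proof of Theorem \ref{main}}\label{sec:proof}

We keep the notation of Subsection \ref{sec:arcs}. In the lemmas of this section we suppose, for a contradiction, that
\[s\ge4\quad\text{and}\quad G_u\text{ is infinite}.\]
We go through the four cases of Lemma \ref{cases}.

\begin{lemma}\label{case1}
Case {\rm(1)} of Lemma \ref{cases} does not occur.
\end{lemma}

\begin{proof}
By \eqref{last} and Lemma \ref{infinite}, $P(s-1)$ is a nontrivial intransitive normal subgroup of the transitive group $B_{s-1}$. So it suffices to show that $B_{s-1}$ is primitive. This is clear if $q$ is a prime.

Let $d=7$ and $L\ge\A_7$. A transitive subgroup of index dividing $6$ in one of the primitive groups $\Sy_6$, $\A_6$, $\PGL(2,5)$ and $\PSL(2,5)$ is again one of these four groups. Now apply \eqref{chain}.

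Let $L$ have socle $\PSL(2,q)$, with $q=p^f\ge4$. Then $B$ has a primitive normal subgroup $B_0=\ZZ_p^f{:}C$, where $C$ is a point-stabilizer of order $(q-1)/\gcd(2,q-1)>1$. By \eqref{chain}, $B_{s-1}\cap B_0$ has $p$-power index in $B_0$. It is therefore $B_0$ or a conjugate of the maximal subgroup $C$. A nontrivial normal subgroup of a transitive group fixes no point, so $B_0\le B_{s-1}$.
\end{proof}

\begin{lemma}\label{case2}
Case {\rm(2)} of Lemma \ref{cases} does not occur.
\end{lemma}

\begin{proof}
Assume that it does.

\smallskip
\emph{Step 1. If $n\le s-2$, then $Q(n)$ is transitive and $B_{n+1}=B$.}

By induction we may assume that $B_n=B$. Let $\alpha=(v_0,\dots,v_n)$ and $K=G_\alpha$, so that $K$ induces $B$ on both $\Delta(\alpha)$ and $\Delta(\alpha^-)$. Suppose that $Q(n)$ is intransitive. Then it is trivial on a top $\Sigma$. So the kernel $K^+$ of $K$ on $\Sigma(\alpha)$ contains the kernel $Q_{v_0}\cap K$ of $K$ on $\Delta(\alpha^-)$.

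If $K^+$ were transitive on $\Delta(\alpha^-)$, then $K/K^+\cong B^\Sigma$ would be a quotient of $H$, contrary to (2a). Hence $K^+$ lies in the kernel $K^-$ of $K$ on $\Sigma'(\alpha^-)$ for some top $\Sigma'$. If $K^+\ne K^-$, then $B^{\Sigma'}$ is a proper quotient of $B^\Sigma$, and hence a quotient of $H$. This again contradicts (2a). So the soluble group $K/K^+$ acts faithfully and primitively on both $\Sigma'(\alpha^-)$ and $\Sigma(\alpha)$. The complements to the socle of a soluble primitive group are conjugate, so these two actions are equivalent. This contradicts \eqref{product}.

Thus $Q(n)$ is transitive. Applied to $\alpha^-$, this gives $K=(Q_{v_n}\cap K)K_w$ for $w\in\Delta(\alpha^-)$. The first factor is trivial on $\Delta(\alpha)$, so $B_{n+1}=B$.

\smallskip
\emph{Step 2. If $a,b\in\Ga(u)$ are distinct, then $Q_a\cap Q_u$ is transitive on $\Delta_b$.}

Let $K=G_{(a,u,b)}$. By Step 1, $K$ induces $B$ on $\Delta_b$, and $Q_a\cap K$ is transitive on $\Delta_b$. If the normal subgroup $Q_a\cap Q_u$ of $K$ is intransitive on $\Delta_b$, then it is trivial on $\Sigma_b$ for some top $\Sigma$. In that case $K$ has a chief factor of order $|\Sigma|$ between $Q_a\cap Q_u$ and $Q_a\cap K$. Then so does $K/Q_u\cong H$, contrary to (2a).

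\smallskip
\emph{Step 3. There is a top $\Sigma$ with the following property, for all distinct $a,b\in\Ga(u)$. If $x\in Q_u$ fixes a vertex of $\Delta_a$ and is trivial on $\Sigma_b$, then $x$ is trivial on $\Sigma_c$ for every $c\ne a$.}

Let $R_v$ consist of the elements of $Q_v$ which are trivial on $\Sigma(v,w)$ for all tops $\Sigma$ and all $w\in\Ga(v)$. This is a normal system. Apply (2b) to $Q(1)$. The corresponding verbal subgroup of $Q_v$ lies in $R_v$, and so $R(1)\ne1$.

By \eqref{last}, there is a least $n$ with $2\le n\le s-1$ such that $R(n)$ is intransitive. Since $R(n)\unlhd B_n=B$, it is trivial on some top $\Sigma$. If $n=2$, then Lemma \ref{link}, applied to a $1$-arc, gives $b\ne c$ such that $Q_b\cap Q_u$ is trivial on $\Sigma_c$. This contradicts Step 2.

So $n\ge3$, and $R(2),\dots,R(n-1)$ are transitive. Let $x\in Q_u$ fix a $2$-arc $(u,a,a')$, and extend this to an $(n-1)$-arc $\alpha$. By Lemma \ref{extend}, we may multiply $x$ by an element of $R_u$ so that it fixes $\alpha$. This does not alter its action on any $\Sigma_c$. The assertion now follows from Lemma \ref{link}, in which there is only one class.

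\smallskip
\emph{Step 4. The contradiction.}

Let $W$ be the group induced by $Q_u$ on the disjoint union of the sets $\Sigma_a$, and let $W_a\unlhd W$ be the image of $Q_a\cap Q_u$. Put $e=|\Sigma|\ge2$. By Step 3, $W_a$ is faithful on $\Sigma_b$ for $b\ne a$. Hence $W_a\cap W_b=1$, and $W_a$ and $W_b$ commute. For a third neighbor $c$ of $u$, they induce on $\Sigma_c$ commuting transitive normal subgroups of $B^\Sigma$. Both of these must be the socle. Thus $|W_a|=e$, and the group $Y=\langle W_a\mid a\in\Ga(u)\rangle$ induces a regular group on each $\Sigma_c$.

Fix $a$ and $a'\in\Delta_a$. Let $Y_0$ consist of the elements of $Y$ induced by elements of $Q_u$ fixing $a'$. Since $R(1)\ne1$, the group $R_u$ has at most $q/2$ orbits on $\Delta_a$, and so $|Y:Y_0|\le q/2$. The group $Y_0$ fixes a point of $\Sigma_a$ and is therefore trivial on $\Sigma_a$. By Step 3 it is faithful on $\Sigma_b$ for $b\ne a$, so $|Y_0|\le e$. Counting the elements of the subgroups $W_a$, we get
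\[1+(q+1)(e-1)\le|Y|\le qe/2,\]
which is impossible as $e-1\ge e/2$.
\end{proof}

\begin{lemma}\label{case3}
In case {\rm(3)} of Lemma \ref{cases}, we have $D\le P(n)$ for $2\le n\le s-1$.
\end{lemma}

\begin{proof}
Let $S$ and $\Sigma$ be as in Lemma \ref{cases}(3). If $D\le B_n$, then a normal subgroup of $B_n$ either contains $D$, or is soluble and trivial on $\Sigma$.

We first show that $D\le Q(n)$ for $n\le s-2$. By induction and \eqref{chain} we may assume that $D\le B_n$. Let $\alpha=(v_0,\dots,v_n)$, and let $K^+$ and $K^-$ be the kernels of $G_\alpha$ on $\Sigma(\alpha)$ and $\Sigma(\alpha^-)$. The group $K^-/(Q_{v_0}\cap G_\alpha)$ is soluble. So if $Q(n)$ is soluble, then $K^-$ induces a soluble normal subgroup of $B_n$ on $\Delta(\alpha)$, and hence $K^-\le K^+$. Some element of $G$ reverses $\alpha$. It follows that $K^-=K^+$, and that the two actions of $G_\alpha/K^+\cong B_n^\Sigma$ have isomorphic point-stabilizers. By \eqref{product}, this group is the product of those stabilizers, contrary to (3a). Thus $D\le Q(n)$ for $n\le s-2$, and $D\le B_n$ for $n\le s-1$.

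Let $a,c\in\Ga(u)$ be distinct. The normal subgroups $Q_u$ and $Q_a\cap G_{(a,u,c)}$ of $G_{(a,u,c)}$ induce $Q(1)$ and $Q(2)$ on $\Delta_c$. Their commutator lies in $Q_a\cap Q_u$, and $D$ is perfect. So $Q_a\cap Q_u$ induces a group containing $D$ on $\Delta_c$. The groups $Q_a\cap Q_u$ are normal in $Q_u$, and iterated commutators show that the same holds for
\[N_c=Q_u\cap\bigcap_{a\in\Ga(u)\setminus\{c\}}Q_a.\]
Let $R_v$ consist of the elements of $Q_v$ which are trivial on every $\Sigma(v,w)$. Then the image of $N_c$ in $G_u/R_u$ contains a subgroup $S_c\cong S$ which is faithful on $\Sigma_c$ and trivial on every other $\Sigma_b$.

We now prove by induction that $D\le R(n)$ for $2\le n\le s-1$. Suppose that $R(2)$ is trivial on $\Sigma$. Then so is $P(2)$, and hence $P_a\le R_u$ for $a\in\Ga(u)$. By Lemma \ref{infinite}, $P_a$ is nontrivial on $\Delta_b$ for $b\ne a$, so $R(1)\ne1$. Lemma \ref{link}, applied to a $1$-arc, gives $b\ne c$ such that every element of $Q_u$ trivial on $\Sigma_b$ is trivial on $\Sigma_c$. This contradicts the existence of $S_c$. So $D\le R(2)$.

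Let $n\ge3$, and let $\alpha=(u,a,a',\dots)$ be an $(n-1)$-arc. Since $R(n-1)\ne1$, we may choose distinct $b$ and $c$ in one class of Lemma \ref{link}. The group $S_c$ lies in the image of $G_{(u,a,a')}$. It is perfect, while $B_j/R(j)$ is soluble for $2\le j<n$. By repeated use of Lemma \ref{extend}, $S_c$ lies in the image of $G_\alpha$. Now Lemma \ref{link} shows that $R(n)$ is nontrivial on $\Sigma$, so $D\le R(n)$.

Finally, $R_v/P_v$ is soluble, and hence so is $R(n)/P(n)$. Therefore $D\le P(n)$.
\end{proof}

By \eqref{last} and Lemma \ref{case3}, the group $D$ cannot be transitive. So in all remaining cases
\[L=V{:}B\text{ is affine},\qquad|V|=d=r^m\text{ with $r$ prime},\qquad q\ge6.\]
We record two facts.

\begin{enumerate}
\item[(F1)] \emph{If $N\unlhd G_u$ is transitive on $\Ga(u)$, then $N_a$ is transitive on $\Delta_a$.} Indeed, for $b\ne a$, some pair in $\Delta_a\times\Delta_b$ lies in one $N$-orbit on the disjoint union of the sets $\Delta_c$. By \eqref{product}, every pair does. Taking for $N$ the preimage of $V$, we see in particular that $Q_u$ is transitive on $\Delta_a$.
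\item[(F2)] \emph{Let $X$ be a finite group with a normal subgroup $V_0\cong V$ whose non-identity elements are conjugate in $X$. If $p\ne r$ is a prime, then an $\FF_pX$-module on which $V_0$ acts nontrivially has dimension at least $q$.} Indeed, by Brauer's permutation lemma, $X$ is transitive on the $q$ nontrivial linear characters of $V_0$ over $\overline{\FF}_p$.
\end{enumerate}

A \emph{layer} is a pair $(\Sigma,T)$, where $\Sigma$ is a $B$-invariant partition of $\Delta$ and $T$ is a normal subgroup of $B^\Sigma$ of prime order $p$. Such a group $T$ is semiregular, so $p$ divides $q$ and $p\ne r$. Given a layer, let $X$ and $W$ be the groups induced by $G_u$ and $Q_u$ on the disjoint union of the sets $\Sigma_a$. Then $X/W=L$. Let $T_a$ be the copy of $T$ acting on $\Sigma_a$, and put
\[Y=W\cap\prod_{a\in\Ga(u)}T_a\ \unlhd\ X.\]
We call the layer \emph{large} if $|Y|\ge p^q$.

\begin{lemma}\label{layer}
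Let $n\ge3$ be least such that $P(n)$ is intransitive. Then $T\le P(n)^\Sigma$ for every large layer $(\Sigma,T)$.
\end{lemma}

\begin{proof}
By \eqref{last}, $n$ exists and $n\le s-1$. Suppose that $T\cap P(n)^\Sigma=1$. Let $\alpha=(u,a,\dots)$ be an $(n-1)$-arc, and let $Y_0$ consist of the elements of $Y$ induced by elements of $G_\alpha$. As $T$ is semiregular, $Y_0$ is trivial on $\Sigma_a$. By Lemma \ref{link}, an element of $Y_0$ which is trivial on $\Sigma_b$ is trivial on $\Sigma_c$ for all $c$ in the class of $b$. Hence $|Y_0|\le p^k$, where $k$ is the number of orbits of $P(n-1)$.

By Lemma \ref{extend}, $|Y:Y_0|$ divides the product of the numbers of orbits of $P(1),\dots,P(n-2)$. If $n=3$, then this product divides $q$, and $k\le q/2$ by Lemma \ref{infinite}. If $n\ge4$, then it divides $q^2$, and $k=1$. In both cases $|Y|\ge p^q$ forces $p^{\lfloor q/2\rfloor}\le q$. This is false for $q\ge6$.
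\end{proof}

\begin{lemma}\label{prime}
Let $(\Sigma,T)$ be a layer with $|\Sigma|=|T|=p$. If $B^\Sigma=T$ or $B\le\GaL(1,d)$, then the layer is large.
\end{lemma}

\begin{proof}
Here $B^\Sigma\le\AGL(1,p)$. Let $\chi_a\colon W\to\FF_p^*$ describe the action of $W$ on $T_a$ by conjugation. Then $Y=\bigcap_a\ker\chi_a$ is the Sylow $p$-subgroup of $W$, and $Y\ne1$ by (F1). As $L$ is primitive, the characters $\chi_a$ are pairwise distinct or all equal. If they are distinct, then the $W$-submodule $Y$ of $\prod_aT_a$ contains some $T_a$. It then contains all of them, and we are done.

Assume that they are all equal. Then $Z=W/Y$ is a cyclic central subgroup of $X/Y$. Let $N$ be the preimage of $V$ in $X/Y$. We claim that $X/Y$ has a normal subgroup $V_0$ which maps isomorphically onto $V$. This is clear if $Z=1$. So let $Z\ne1$. Then $p$ is odd and $B\le\GaL(1,d)$. Put $C=B\cap\GL(1,d)$. Since $B/C$ is transitive on the $C$-orbits, $q/|C|$ divides $m$. In particular, $C\ne1$.

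Commutators in $N$ define a $B$-invariant alternating $\FF_r$-bilinear form on $V$. Suppose that it is nonzero. Then it is nondegenerate, and $m$ is even. The adjoint map inverts $C$, so it restricts to an automorphism of order at most $2$ of the field $\FF_r[C]\subseteq\FF_d$. It follows that $|C|\le\sqrt d+1$, and so
\[\sqrt d-1\le q/|C|\le m.\]
As $q\ge6$, this leaves $d=9$ or $16$. The first is excluded because the odd prime $p$ divides $q$. The second is excluded because $q/|C|$ divides $\gcd(15,4)=1$. Thus $N$ is abelian. Now $C$ has order prime to $r$, centralizes $Z$, and fixes no non-identity element of $V$. Hence $V_0=[\mathbf O_r(N),C]$ is as claimed.

If $V_0$ centralized $Y$, then the Sylow $r$-subgroup of its preimage in $X$ would be normal in $X$, of order $d$, and transitive on $\Ga(u)$. This contradicts (F1). So $|Y|\ge p^q$ by (F2).
\end{proof}

If $B\le\GaL(1,d)$, then a generator of $\FF_d^*$ identifies $\Delta$ with $\ZZ_q$, and $B$ acts by maps $x\mapsto\lambda x+c$. For each divisor $k$ of $q$, the residue classes modulo $k$ form a $B$-invariant partition, which we identify with $\ZZ_k$.

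\begin{lemma}\label{four}
Assume that $B\le\GaL(1,d)$ and $4$ divides $q$. Let $\Sigma=\ZZ_4$, and let $T$ be generated by $x\mapsto x+2$. Then $(\Sigma,T)$ is a large layer.
\end{lemma}

\begin{proof}
The affine group of $\ZZ_4$ is dihedral of order $8$ with center $T$, and each of its transitive subgroups contains $T$. So $(\Sigma,T)$ is a layer and $W$ is a $2$-group. Moreover, $Y$ is central in $W$ and contains all squares and commutators of $W$. By (F2) it suffices to show that $V$ acts nontrivially on the $L$-module $Y$. Suppose that it acts trivially. Then an element of $Y$ which is trivial on one $\Sigma_a$ is the identity.

As $r$ is odd, the preimage of $V$ in $X$ splits as $W{:}V$. Put $K=[W,V]$, so that $K=[K,V]$. Both $KV=\mathbf O^2(WV)$ and $K=W\cap KV$ are normal in $X$. By (F1), $K$ induces a transitive group $J$ on $\Sigma_a$, the same group for every $a$.

Assume first that $J$ has an element of order $4$. Then
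\[T=\{j\in J\mid(ij)^2=i^2\text{ for all }i\in J\}.\]
Let $k\in K$ act on $\Sigma_a$ as an element of $T$. For every $x\in K$, the element $(xk)^2x^{-2}$ of $Y$ is trivial on $\Sigma_a$, and so is the identity. It follows that $k\in Y$. Hence $K/(K\cap Y)\cong J/T$ is an $L$-module of order $2$ or $4$. Since $K=[K,V]$, this contradicts (F2).

So $J\cong\ZZ_2^2$, and $K$ is elementary abelian. Then $\mathbf C_K(V)=1$, and so $K\cap Y=1$. Thus $W$ centralizes $K$, and $K$ embeds as an $L$-module in the permutation module $\prod_aJ/T=\bigoplus_a\FF_2e_a$. Since $K=[K,V]\ne1$, it follows from (F2) that $K$ is the submodule of vectors with coordinate sum zero. Fix $a$. The vectors $e_a+e_b$ with $b\ne a$ form a basis of $K$. The group $Q_a$ permutes them transitively, by (F1) applied at $a$, and it acts trivially on $\Sigma_a$. So they all induce the same permutation of $\Sigma_a$. Then $|J|\le2$, a contradiction.
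\end{proof}

We can now complete the argument.

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $G$ is $s$-arc-transitive but not $(s+1)$-arc-transitive for some $s\ge4$. By Lemmas \ref{case1}--\ref{case3}, we are in case (3) of Lemma \ref{cases} with $D$ intransitive, or in case (4). Let $n$ be as in Lemma \ref{layer}. We obtain a contradiction by showing that $P(n)$ is transitive.

In case (3), let $\Sigma$ be the set of $D$-orbits. By (3b) and Lemma \ref{prime}, $(\Sigma,B^\Sigma)$ is a large layer. So $P(n)$ is transitive on $\Sigma$ by Lemma \ref{layer}. It contains $D$ by Lemma \ref{case3}, and so it is transitive on $\Delta$.

In case (4), it suffices to show that $P(n)$ is transitive on $\ZZ_{p^e}$ for each prime power $p^e$ exactly dividing $q$, for then its orbits on $\ZZ_q$ have length divisible by $q$. Recall that a map $x\mapsto\lambda x+c$ with $p\nmid c$ and $\lambda\equiv1\pmod p$ is a single cycle on $\ZZ_{p^e}$, provided that $\lambda\equiv1\pmod4$ when $4$ divides $p^e$. By Lemmas \ref{layer} and \ref{prime}, $P(n)$ induces every translation of $\ZZ_p$. This settles all cases except $p=2$ and $e\ge2$. In that case, Lemmas \ref{layer} and \ref{four} give an element of $P(n)$ with $\lambda\equiv1$ and $c\equiv2\pmod4$. On the residues $2y+\varepsilon$, with $\varepsilon\in\{0,1\}$ fixed, it acts as
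\[y\mapsto\lambda y+\tfrac12\bigl(c+(\lambda-1)\varepsilon\bigr),\]
which is a single cycle on $\ZZ_{2^{e-1}}$. As $P(n)$ also interchanges the even and odd residues, it is transitive on $\ZZ_{2^e}$.

Thus $G$ is $s$-arc-transitive for every $s$. If $\Ga$ had a cycle of length $g$, then some $g$-arc would have equal first and last vertices. Changing its last vertex would give a $g$-arc without this property. Hence $\Ga$ is a tree.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
We may assume that $s\ge4$, so $G_v$ is finite by Theorem \ref{main}. The lift $\widetilde G$ of $G$ to the universal covering tree of $\Ga$ is the amalgamated product of the finite groups $G_v$ and $G_{\{u,v\}}$ over $G_{uv}$. It is therefore residually finite. Only finitely many of its elements move a given vertex by a distance at most $2$. So $\widetilde G$ has a normal subgroup $N$ of finite index whose non-identity elements move every vertex by at least $3$. The quotient of the tree by $N$ is a finite graph of valency $d$. On it, $\widetilde G/N$ acts faithfully and $s$-arc-transitively, with the same local action as $G$. Now apply the theorem of Weiss \cite{Weiss}, in the form stated in \cite[Theorem 2.5]{Lu}.
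\end{proof}

\section{Edge-primitive graphs and an example}\label{sec:edge}

The following proof combines Lu's use of normal subgroups of $2$-transitive groups \cite{Lu} with the quasi-center arguments of Burger and Mozes \cite{BM}.

\begin{proof}[Proof of Theorem \ref{edge}]
The last assertion follows from Theorem \ref{main}. Let $G=\Aut\Ga$. Its vertex-stabilizers are compact and open, and its nontrivial normal subgroups are edge-transitive. For a closed subgroup $X$, let $\QZ(X)$ be the group of elements of $X$ whose centralizer is open in $X$. It contains every discrete normal subgroup of $X$.

Let $X\unlhd G$ be closed, and suppose that $\QZ(X)\ne1$. Then $\QZ(X)$ is edge-transitive. Since $\Ga$ is connected and locally finite, some finitely generated subgroup of $\QZ(X)$ is edge-transitive. The centralizer in $X$ of this subgroup is open in $X$ and semiregular on the edges, so $X$ is discrete. In particular $\QZ(G)=1$, and $G$ has no nontrivial discrete normal subgroup.

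By compactness, the intersection of a chain of closed edge-transitive subgroups is edge-transitive. So $G$ has a minimal nontrivial closed normal subgroup $M$. It is not discrete, and hence $\QZ(M)=1$. Also $\mathbf C_G(M)=1$, since otherwise $M$ would be semiregular on the edges. Each $M_v^{\Ga(v)}$ is a nontrivial normal subgroup of a $2$-transitive group. It is not regular, as otherwise $M$ would have trivial arc-stabilizers. So it is primitive or a Frobenius group \cite[Theorem 10.4]{Wielandt}. In either case, its normal subgroups are transitive or semiregular.

By a \emph{half} of $\Ga$ we mean one of the two parts if $\Ga$ is bipartite, and the whole vertex set otherwise. Let $N\ne1$ be a closed normal subgroup of $M$. It is not discrete, so $N_v^{\Ga(v)}$ is not semiregular for some $v$. Hence $N_w$ is transitive on $\Ga(w)$ for all $w\in v^M$. For $u\in\Ga(v)$, it follows that the half containing $u$ lies in one $N$-orbit.

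Suppose that $N_1\ne1$ is a closed normal subgroup of $M$ with $N\cap N_1=1$. Then $N$ centralizes $(N_1)_u$, which therefore fixes that half pointwise. Distinct vertices have distinct neighborhoods, since otherwise $2$-arc-transitivity would make $\Ga$ a finite complete bipartite graph. So $(N_1)_u=1$ and $N_1$ is discrete, a contradiction.

Thus the nontrivial closed normal subgroups of $M$ form a family closed under finite intersections. Hence some half lies in a single orbit of each of them, and by compactness their intersection is nontrivial. This intersection is normal in $G$, so it equals $M$. Therefore $M$ is topologically simple.
\end{proof}

We end with the example announced in Remark (1).

\begin{example}\label{ex}
Let $X$ be the split simply connected Kac--Moody group over $\FF_9$ whose Coxeter diagram is a path on the nodes $1,2,3,4$, with labels $m_{12}=m_{34}=3$ and $m_{23}=6$. In characteristic $3$, the graph automorphism of the subgroup $\mathrm G_2(9)$ extends to an automorphism $\theta$ of $X$ which has finite order, preserves the standard Borel subgroup and reverses the diagram. See \cite{Hee}; over $\FF_9$ this can also be read off from the Curtis--Tits presentation \cite{AM}. Write $X_J$ for the standard parabolic subgroup of type $J$.

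Let $\Ga$ be the bipartite graph whose vertices are the cosets of $X_{124}$ and of $X_{134}$, two cosets of different types being adjacent when they meet. Its edges correspond to the cosets of $X_{14}$. It is connected and has valency $91$. The group $X\langle\theta\rangle$ is vertex-transitive, and its local action contains $\PSL(3,9)$ acting on the projective plane.

Let $u=X_{124}$ and $v=X_{134}$. The subgroup $\SL(2,9)$ belonging to the node $4$ fixes $\Ga(u)$ pointwise and acts nontrivially on $\Ga(v)$. So the pointwise stabilizer of $\Ga(u)$ induces on $\Ga(v)\setminus\{u\}$ an insoluble normal subgroup of $B$. This contains the transitive group $9^2{:}\SL(2,9)$. Hence $\Ga$ is $3$-arc-transitive.

The only subgroups strictly between $X_{14}$ and $X$ are $X_{124}$ and $X_{134}$, and $\theta$ interchanges them. So $X_{14}\langle\theta\rangle$ is maximal in $X\langle\theta\rangle$, and $\Ga$ is edge-primitive.

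The Weyl group is infinite, so the Borel subgroup has orbits of unbounded lengths $9^{\ell(w)}$ on the chambers of the building. Each edge of $\Ga$ consists of $100$ chambers. Hence the vertex-stabilizers in $\Aut\Ga$ are infinite. Finally, the images of $\{u,v\}$ under the dihedral group generated by the simple reflections $2$ and $3$ form a cycle of length $12$. So $\Ga$ is not a tree.
\end{example}

\end{document}
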